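# The Bourgain–Brezis–Mironescu formula in homotopy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ and $N$ be closed manifolds with $m=\dim M\ge2$. We prove that for every $0<s<1$, every continuous map $f:M\to N$ is homotopic to a map $g$ with
$$\int_M|Dg|^m\le C(1-s)[f]_{W^{s,m/s}}^{m/s},$$
where $C$ stays bounded as $s\to1$. The right side can be replaced by the smaller gap potential of Bourgain, Brezis and Nguyen. Thus the least critical Sobolev energy of a homotopy class is, up to constants, independent of the order of differentiability. For $M=S^m$ we show that the least energies satisfy the exact Bourgain–Brezis–Mironescu formula as $s\to1$, uniformly over all homotopy classes. In particular, the sharp estimate for the Hopf invariant, and the known estimates for all rational homotopy invariants, hold for every $s>0$. This answers questions of Van Schaftingen and of Park and Schikorra.

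## 1. Introduction

The Bourgain–Brezis–Mironescu (BBM) formula [BBM1] says that $(1-s)[f]^p_{W^{s,p}}$ tends to a multiple of $\|\nabla f\|_p^p$ as $s\to1$. Brazke, Schikorra and Yung [BSY] and Dughayshim [D] made it quantitative by comparing fractional seminorms with sharp dependence on $s$. For fixed $s<1$, no fractional seminorm controls the gradient. We show that in the conformally invariant case it does so *up to homotopy*, with the sharp dependence on $s$.

Throughout, $m\ge2$, $M$ is a closed connected Riemannian $m$-manifold, and $N\subset\mathbb R^\nu$ is a closed connected smooth submanifold. For a linear map $A$ on an $m$-dimensional Euclidean space, $|A|$ is the operator norm and
$$\|A\|^m=\int_{S^{m-1}}|A\omega|^m\,d\omega .$$
For $p>m$ and $\delta>0$ define
$$\mathcal E(f)=\int_M\|Df\|^m,\qquad \mathcal E_p(f)=\iint_{M\times M}\frac{|f(x)-f(y)|^p}{d(x,y)^{2m}}\,dx\,dy,$$
$$\mathcal G_\delta(f)=\iint_{|f(x)-f(y)|>\delta}\frac{dx\,dy}{d(x,y)^{2m}} .$$
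Thus $\mathcal E_p(f)=[f]^p_{W^{s,p}}$ with $s=m/p$, and $p-m=(1-s)p$. For smooth $f$, the BBM formula reads $(p-m)\mathcal E_p(f)\to\mathcal E(f)$ as $p\downarrow m$. On $S^m$ we use the chordal distance, so all three functionals are preserved by stereographic projection to $\mathbb R^m$.

For a free homotopy class $\alpha$, let $\mathcal E_p(\alpha)$ and $\mathcal G_\delta(\alpha)$ be the infima over continuous maps in $\alpha$, and let $\mathcal E(\alpha)$ be the infimum over Lipschitz maps. The class of $f$ is written $[f]$.

### Previous results

* **Degree.** For $f:S^m\to S^m$ one has $|\deg f|\le C\mathcal E_p(f)$ for all $p>m$ [BBM2]. Moreover $|\deg f|\le C\delta^m\mathcal G_\delta(f)$ for small $\delta$ [BBN, N3].
* **Hopf invariant.** For $f:S^{m}\to S^{2k}$ with $m=4k-1$, Rivière's inequality [R] (see [SVS] for $k>1$) is
$$|\deg_Hf|\le C\,\mathcal E(f)^{1+1/m}.\tag{1.1}$$
Van Schaftingen [VS] asked for a fractional version. Schikorra and Van Schaftingen [SVS] proved one for $s\ge1-\frac1{4k}$. They also showed that the analytic estimate behind their proof is false for $s<\frac{2k}{2k+1}$.
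* **Rational homotopy.** Let $N$ be simply connected and let $\chi:\pi_m(N)\to\mathbb R$ be a homomorphism. Building on [HR], Park and Schikorra [PS, Theorem 1.1] found an integer $\ell\ge0$ and a threshold $\beta_0<1$ such that, for Lipschitz $f$,
$$|\chi([f])|\le C\,[f]_{W^{s,m/s}}^{(m+\ell)/s}\qquad(\beta_0<s\le1).\tag{1.2}$$
They asked whether one can take $\beta_0=0$ [PS, Question 1.2].
* **Arbitrary targets.** Van Schaftingen [VS] proved that a map on $S^m$ with $\mathcal G_\delta(f)\le\lambda$ decomposes, up to homotopy, into at most $C\lambda$ maps from a finite set. His bound for the size of this set is doubly exponential in $\lambda$.
* **Dependence on $s$.** For maps between spheres and fixed $\alpha$, Mazowiecka and Schikorra [MS] proved that $s\mapsto\mathcal E_{m/s}(\alpha)$ is continuous on $(0,1)$. They raised the problem of the limit $s\to1$.

### New results

**Theorem A.** There is $\delta_0=\delta_0(M,N)>0$ with the following property. For every $p_0>m$ there is $C=C(M,N,p_0)$ such that
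$$C^{-1}\mathcal E(\alpha)\le\delta^m\mathcal G_\delta(\alpha)\le C\mathcal E(\alpha),\qquad C^{-1}\mathcal E(\alpha)\le(p-m)\mathcal E_p(\alpha)\le C\mathcal E(\alpha)$$
for all homotopy classes $\alpha$ of maps $M\to N$, all $0<\delta\le\delta_0$, and all $m<p\le p_0$.

There is no assumption on the topology of $M$ or $N$. On the sphere we also obtain the exact constant, although minimizers need not exist and minimizing sequences may bubble.

**Theorem B.** Let $M=S^m$. There is $C=C(m,N)$ such that, for all homotopy classes $\alpha$ and all $m<p\le m+1$,
$$\big|(p-m)\mathcal E_p(\alpha)-\mathcal E(\alpha)\big|\le C(p-m)^{1/m}\,\mathcal E(\alpha).$$

We do not claim that the exponent $1/m$ is optimal.

By Theorem A, every bound for a homotopy invariant in terms of $\int|Df|^m$ holds for all the fractional energies as well.

**Corollary.** Fix $s_0>0$. For continuous $f:S^m\to N$, let $\Lambda(f)$ be either $(1-s)[f]^{m/s}_{W^{s,m/s}}$ with $s_0\le s<1$, or $\delta^m\mathcal G_\delta(f)$ with $0<\delta\le\delta_0$. The constants below do not depend on $f$, $s$ or $\delta$.

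1. If $m=4k-1$ and $N=S^{2k}$, then $|\deg_Hf|\le C\Lambda(f)^{1+1/m}$.
2. In the setting of (1.2), $|\chi([f])|\le C\Lambda(f)^{1+\ell/m}$. Thus one can take $\beta_0=0$.
3. The best constant $C_p$ in $|\deg f|\le C_p\,\mathcal E_p(f)$, for $f:S^m\to S^m$, satisfies
$$\lim_{p\downarrow m}\frac{C_p}{p-m}=\frac1{|S^{m-1}|\,|S^m|}.$$

The exponent in part 1 is optimal [SVS]. By the upper bounds in Theorem A, so are the factors $1-s$ and $\delta^m$.

The comparison extends to the two families of seminorms studied in [D]. For $f$ on $\mathbb R^m$, with Poisson extension $u(\cdot,t)=P_t*f$, these are $[f]_{W^s_{p,q}}=\|w_f\|_{L^p}$ and $[f]_{E^s_{p,q}}=\|e_f\|_{L^p}$, where
$$w_f(x)^q=\int_{\mathbb R^m}\frac{|f(x+h)-f(x)|^q}{|h|^{m+sq}}\,dh,\qquad e_f(x)^q=\int_0^\infty|t^{1-s}\partial_tu(x,t)|^q\,\frac{dt}t .$$

**Theorem C.** Let $1<q<\infty$, $0<s_0\le s<1$ and $p=m/s$. For every class $\alpha$ of maps $S^m=\mathbb R^m\cup\{\infty\}\to N$,
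$$\inf_{f\in\alpha}(1-s)^{p/q}[f]^p_{W^s_{p,q}}\approx\inf_{f\in\alpha}(1-s)^{p/q}[f]^p_{E^s_{p,q}}\approx\mathcal E(\alpha).$$
The infima are over smooth maps that are constant near $\infty$. The constants depend only on $m,N,q,s_0$.

Its proof also gives the inequality left open in [D, Question 1.18]; see Lemma 6.1.

### Method

Following [BBM2, BBN], we extend $f$ to hyperbolic space by averaging. The extension stays near $N$ outside $n$ unit balls, where $n$ is bounded by a multiple of the energy. In [VS] these balls are merged into disjoint round balls, whose boundary area can be exponential in $n$.

We merge *convex hulls* instead. The measure of the hyperplanes meeting a set is subadditive under merging and dominates the volume, so the total size remains linear in $n$. A related linear bound for volumes of hyperbolic convex hulls is due to Benjamini and Eldan [BE]. The surfaces parallel to a convex body are almost conformal to the round sphere (compare [E]), so restricting the extension to them gives maps of controlled energy. Integrating over these surfaces produces the factor $1-s$ with its exact constant, much as the ball construction of Jerrard and Sandier [J, S] produces the logarithm in Ginzburg–Landau theory.

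## 2. Preliminaries

The norm $\|\cdot\|$ is invariant under isometries of the domain, and every linear contraction between $m$-dimensional Euclidean spaces is a convex combination of isometries. Hence
$$\|BAB'\|\le|B|\,\|A\|\,|B'|.\tag{2.1}$$
Fix $\tau>0$ such that the nearest-point projection $\Pi$ onto $N$ is smooth on the closed $\tau$-neighbourhood of $N$. On this neighbourhood $|D\Pi(y)|\le1+C\operatorname{dist}(y,N)$.

The upper bounds are essentially known (see [BBM1, N1]). We include a proof because we need the constant in (2.3).

**Lemma 2.1.** For Lipschitz $g:M\to N$, $\delta>0$ and $m<p\le p_0$,
$$\delta^m\mathcal G_\delta(g)+(p-m)\mathcal E_p(g)\le C\mathcal E(g).\tag{2.2}$$
If $M=S^m$, then
$$(p-m)\mathcal E_p(g)\le\frac{p(p-1)}{m(m-1)}(\operatorname{diam}N)^{p-m}\,\mathcal E(g).\tag{2.3}$$

*Proof.* Let $\Omega\subset\mathbb R^m$ be convex and let $\Psi\ge0$ be convex and nondecreasing. Write $y=x+t\omega$ and apply Jensen's inequality along the segment $[x,y]$. This gives
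$$\begin{aligned}\iint_{\Omega\times\Omega}\frac{\Psi(|g(x)-g(y)|)}{|x-y|^{2m}}&\le\int_\Omega\int_{S^{m-1}}\int_0^\infty\Psi(t|Dg(x)\omega|)\frac{dt}{t^{m+1}}\,d\omega\,dx\\&=\int_0^\infty\frac{\Psi(v)}{v^{m+1}}dv\int_\Omega\|Dg\|^m .\end{aligned}$$
For $\Psi(v)=(2v/\delta-1)_+$, the $v$-integral equals $C_m\delta^{-m}$. For $\Psi(v)=v^p$, continued along its tangent line beyond $v=\operatorname{diam}N$, it equals
$$\frac{p(p-1)}{m(m-1)}\,\frac{(\operatorname{diam}N)^{p-m}}{p-m}.$$
Taking $\Omega=\mathbb R^m$ proves (2.3). On a general $M$, finitely many convex charts cover all pairs $(x,y)$ near the diagonal. The other pairs contribute at most $C\iint|g(x)-g(y)|^m$ to the left side of (2.2), and Poincaré's inequality applies. ∎

For $a\in\pi_m(N,y)$, let $\mathcal E(a)$ be the energy of its free homotopy class. The next lemma is a standard gluing argument (compare [VS, Theorem 1.2]).

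**Lemma 2.2.** (a) For $a,b\in\pi_m(N,y)$, we have $\mathcal E(-a)=\mathcal E(a)$ and $\mathcal E(a+b)\le\mathcal E(a)+\mathcal E(b)$.

(b) Let $f,f':M\to N$ be continuous and agree outside a smooth closed disc $B$. Let $b:S^m\to N$ be obtained by gluing $f|_B$ and $f'|_B$ along $\partial B$. Then $\mathcal E([f])\le\mathcal E([f'])+\mathcal E([b])$.

*Proof.* A Lipschitz map can be made constant near a point $x_0$ at arbitrarily small cost. Indeed, compose it with a radial map that collapses $B(x_0,r)$ and is the identity outside $B(x_0,2r)$. The energy changes by $O(r^m)$.

Next, every $a\in\pi_m(N,y)$ has representatives on $\mathbb R^m$ that equal $y$ outside a compact set and have energy arbitrarily close to $\mathcal E(a)$. To see this, take a nearly minimal map in the free class that is constant outside the unit ball. For a suitable smooth path $c$ from that constant to $y$, insert $c(T^{-1}\log|x|)$ on $1\le|x|\le e^T$. The result represents $a$, and the added energy is $O(T^{1-m})$.

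Reflections and disjoint translates of these representatives prove (a).

In (b), $f$ is homotopic to $f'$ with a sphere in the free class $\pm[b]$ attached at a point $x_0$. Let $g$ be a nearly minimal map homotopic to $f'$ and constant near $x_0$. Carry the sphere along the track of $x_0$ during the homotopy. This shows that $f$ is homotopic to $g$ with a sphere in the same free class attached. Insert a rescaled representative as above in small normal coordinates at $x_0$. ∎

## 3. A convex ball construction

Let $\mathbb H$ be hyperbolic $(m+1)$-space and $\overline{\mathbb H}=\mathbb H\cup S^m$. In the half-space model the metric is $t^{-2}(dx^2+dt^2)$ and the volume element is $t^{-m-1}dx\,dt$.

**Lemma 3.1.** Let $Z\subset\mathbb H$ be covered by $n\ge1$ closed unit balls, and let $R\ge2$. There are smooth compact convex bodies $K_1,\dots,K_k$, at mutual distances greater than $2R$, whose interiors cover $Z$, and such that $\rho=\operatorname{dist}(\cdot,\bigcup_jK_j)$ satisfies
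$$\operatorname{vol}\{\rho\le r\}\le C_mRn\,e^{mr}\qquad(r\ge0).\tag{3.1}$$

*Proof.* Fix $o\in\mathbb H$. For $v\ge0$ and $\theta\in S^m$, let $P(v,\theta)$ be the totally geodesic hyperplane perpendicular at $\exp_o(v\theta)$ to the ray with direction $\theta$. The measure $\cosh^m v\,dv\,d\theta$ on hyperplanes is invariant under isometries, and so does not depend on $o$. Indeed, in the hyperboloid model it is the Lorentz-invariant volume on the unit normals $(\sinh v,\theta\cosh v)$.

For compact $A$, let $W(A)$ be the measure of the set of hyperplanes meeting $A$. Then $W$ is monotone and subadditive, and it has the same finite value on all unit balls. A hyperplane that misses a connected set leaves it in an open half-space. Therefore
$$W(\operatorname{conv}A)=W(A)\qquad\text{if $A$ is connected.}\tag{3.2}$$

Start with the $n$ balls. Whenever two of the current bodies are at distance at most $2R$, join them by a shortest segment and replace them by the convex hull of the union. The segment is covered by $2R+1$ unit balls, so by (3.2) the sum of the values of $W$ increases by at most $CR$. After at most $n-1$ steps we have convex bodies $K_j$ at mutual distances greater than $2R$, with
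$$\sum_jW(K_j)\le CRn .$$

Let $K$ be one of them, and choose $o$ to be the centre of a unit ball in $K$. Let $\sigma(\theta)\ge1$ be the largest $v$ for which $P(v,\theta)$ meets $K$. Since $K$ is connected,
$$W(K)=\int_{S^m}\int_0^{\sigma(\theta)}\cosh^mv\,dv\,d\theta\ge c\int_{S^m}e^{m\sigma(\theta)}d\theta .$$
If $v>\sigma(\theta)$, then $P(\sigma(\theta),\theta)$ separates $\exp_o(v\theta)$ from $K$. This point is therefore at distance at least $v-\sigma(\theta)$ from $K$. Hence
$$\operatorname{vol}\{\operatorname{dist}(\cdot,K)\le r\}\le\int_{S^m}\int_0^{\sigma(\theta)+r}\sinh^mv\,dv\,d\theta\le Ce^{mr}W(K).$$
Summing over $j$ gives (3.1).

Finally, enlarge each $K_j$ slightly to a smooth convex body containing it in its interior. This is possible because hyperbolic convexity is Euclidean convexity in the Klein model. ∎

For the next two statements, let $Z\subset\mathbb H$ be compact and covered by $n$ unit balls. Let $U:\overline{\mathbb H}\setminus Z\to N$ be continuous, and locally Lipschitz in $\mathbb H\setminus Z$. Put $f=U|_{S^m}$. If $Z$ is empty, then $f$ is null-homotopic and $\mathcal E([f])=0$, so we may assume that $Z$ is nonempty.

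**Lemma 3.2.** With $\rho$ as in Lemma 3.1, put $\Sigma_r=\{\rho=r\}$. Then
$$(\tanh r)^m\,\mathcal E([f])\le\int_{\Sigma_r}\|D(U|_{\Sigma_r})\|^m\qquad(0<r\le R).$$

*Proof.* The closed $r$-neighbourhoods of the $K_j$ are disjoint smooth convex bodies. Their boundaries $\Sigma^j$ are the components of $\Sigma_r$. A principal curvature $\kappa\ge0$ of $\partial K_j$ becomes, on $\Sigma^j$,
$$\frac{\kappa+\tanh r}{1+\kappa\tanh r}\in[\tanh r,\coth r].$$

Let $\gamma_j:\Sigma^j\to S^m$ send a point to the endpoint of its outer normal ray. In the hyperboloid model, $z+\mathbf n(z)=\lambda(z)(1,\gamma_j(z))$, where $\mathbf n$ is the outer unit normal and $\lambda>0$. Differentiating and taking Lorentz norms gives
$$\lambda\,|D\gamma_j(\xi)|=|\xi+\mathsf S\xi|,$$
where $\mathsf S$ is the shape operator. Thus $\gamma_j$ is a local diffeomorphism. Since $S^m$ is simply connected, it is a diffeomorphism. The ratio of any two singular values of $D\gamma_j$ is at most
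$$\frac{1+\coth r}{1+\tanh r}=\coth r.$$
By (2.1) and a change of variables,
$$\mathcal E(U\circ\gamma_j^{-1})\le(\coth r)^m\int_{\Sigma^j}\|D(U|_{\Sigma^j})\|^m .$$

The space $\overline{\mathbb H}\setminus\{\rho<r\}$ is a closed $(m+1)$-ball with finitely many disjoint balls removed, so it is $(m-1)$-connected. Its outer sphere is the sum of its suitably oriented inner spheres in $H_m$. By the Hurewicz theorem, the same holds in $\pi_m$. Apply $U_*$ and Lemma 2.2(a). ∎

**Proposition 3.3.** If $|DU|\le L$ in $\mathbb H\setminus Z$, then $\mathcal E([f])\le C_mL^mn$.

*Proof.* Take $R=2$ and integrate Lemma 3.2 over $1\le r\le2$. Then use the coarea formula and (3.1). ∎

We will use the following covering observation. Let $F:\mathbb H\to\mathbb R^\nu$ be $L$-Lipschitz and let $0<\sigma\le L$. Then $\{\operatorname{dist}(F,N)\ge2\sigma\}$ can be covered by
$$n\le C_m(L/\sigma)^{m+1}\operatorname{vol}\{\operatorname{dist}(F,N)>\sigma\}\tag{3.3}$$
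unit balls. Indeed, take a maximal $1$-separated subset. The balls of radius $\sigma/(2L)$ about its points are disjoint and lie in the set on the right.

## 4. Proof of Theorem A

The upper bounds follow from (2.2). For the lower bounds it suffices to prove that
$$\mathcal E([f])\le C\delta^m\mathcal G_\delta(f)\qquad(0<\delta\le\delta_0)\tag{4.1}$$
for every continuous $f$. Indeed, (4.1) implies
$$\mathcal E_p(f)=p\int_0^\infty\delta^{p-1}\mathcal G_\delta(f)\,d\delta\ge\frac{p\,\delta_0^{p-m}}{C(p-m)}\,\mathcal E([f]).$$

All the functionals are unchanged by a constant rescaling of $M$. We may therefore assume that the exponential maps are $2$-bi-Lipschitz on balls of radius $10$. Set
$$\delta_0=\frac{\tau}{2\operatorname{diam}M+5},$$
and assume $\mathcal G_\delta(f)<\infty$.

**Step 1: changing the threshold.** This step follows the scaling idea of [VS]. Put
$$H(x)=\int_{d(x,y)\le3}\frac{(|f(x)-f(y)|-\delta_0)_+}{d(x,y)^{2m}}\,dy,\qquad T=\int_MH .$$
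We claim that
$$T\le C\delta^m\mathcal G_\delta(f).\tag{4.2}$$

In a coordinate ball $\Omega$, let
$$T_\Omega(\delta)=\iint_{\Omega\times\Omega}\frac{(|f(x)-f(y)|-\delta)_+}{|x-y|^{2m}}\,dx\,dy .$$
This is finite because $f$ is bounded and $\mathcal G_\delta(f)<\infty$. With $z_i=x+\frac ik(y-x)$ we have
$$(|f(x)-f(y)|-k\delta)_+\le\sum_{i=0}^{k-1}(|f(z_i)-f(z_{i+1})|-\delta)_+ .$$
The linear map $(x,y)\mapsto(z_i,z_{i+1})$ sends $\Omega^2$ into $\Omega^2$ and has Jacobian $k^{-m}$. Also $|x-y|=k|z_i-z_{i+1}|$. Hence $T_\Omega(k\delta)\le k^{1-m}T_\Omega(\delta)$. In particular,
$$T_\Omega(\delta)\le C\delta\mathcal G_\delta(f)+T_\Omega(2\delta)\le C\delta\mathcal G_\delta(f)+\tfrac12T_\Omega(\delta).$$
Absorb the last term and take $k=\lfloor\delta_0/\delta\rfloor$. This gives $T_\Omega(\delta_0)\le C\delta^m\mathcal G_\delta(f)$. Summing over finitely many charts proves (4.2).

**Step 2: the extension.** For $0<t\le2$, let $F(x,t)$ be the average of $f$ over $B(x,t)$, and put $F(x,0)=f(x)$. Then $F$ is continuous and $|DF|\le C/t$. In other words, $F$ is Lipschitz for the metric $t^{-2}(g_M+dt^2)$. Moreover,
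$$|F(x,t)-f(x)|\le\delta_0+Ct^mH(x).$$
So $\operatorname{dist}(F(x,t),N)>2\delta_0$ forces $t^{-m}\le CH(x)$. Integrating first in $t$, the set of such points has measure at most $CT$ with respect to $t^{-m-1}dx\,dt$.

The set
$$Z=\{(x,t):0<t\le1,\ \operatorname{dist}(F(x,t),N)\ge3\delta_0\}$$
is compact. Take a maximal $c$-separated subset $\{(x_j,t_j)\}_{j=1}^n$ of $Z$ in the above metric, with $c=c(M,N)$ small. As in (3.3),
$$n\le CT,\qquad Z\subset\bigcup_jQ_j,\qquad Q_j=\{(x,t):d(x,x_j)+|t-t_j|\le t_j/4\}.$$
On $(M\times[0,1])\setminus Z$, the map $U=\Pi\circ F$ is defined and satisfies $|DU|\le C/t$.

Suppose $T$ is below a small constant. Then $Z$ is empty, so $f$ is homotopic to $U(\cdot,1)$. For $d(x,y)\le1$ we also have
$$|F(x,1)-F(y,1)|\le\delta_0+CT\le2\delta_0 .$$
By the choice of $\delta_0$, the map $F(\cdot,1)$ takes values in a ball of radius $\tau$ centred on $N$. Hence $f$ is null-homotopic, and (4.1) holds.

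We may therefore assume that $T$ is bounded below by a positive constant. By (4.2), it remains to prove
$$\mathcal E([f])\le C(n+1).\tag{4.3}$$

**Step 3: a height function.** Put $\eta=1/100$. We construct a $\frac12$-Lipschitz function $h:M\to(0,1]$ and a set $I\subset\{1,\dots,n\}$ such that:

* (i) $\int_Mh^{-m}\le C(n+1)$;
* (ii) $h(x_i)\le d(x_i,x_{i'})$ for distinct $i,i'\in I$;
* (iii) for every $j$ there is $i\in I$ with $d(x_j,x_i)<\eta h(x_j)$;
* (iv) for every $j$, either $t_j\ge h(x_j)$ or $t_j<\eta h(x_j)$.

Start with $h=1$ and $I=\emptyset$. To *lower $h$ at $x_j$* means to replace it by
$$\min\{h,\ \tfrac12\eta a+\tfrac12d\},\qquad a=h(x_j),\quad d=d(\cdot,x_j).$$
Since $h\le a+d/2$, this increases $\int h^{-m}$ by at most
$$\int_M\Big[\big(\tfrac{\eta a+d}2\big)^{-m}-\big(a+\tfrac d2\big)^{-m}\Big]\le Ca\int_M(\eta a+d)^{-m-1}\le C .$$

Repeat the following two moves for as long as one of them applies.

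* If (iv) fails for $j$, lower $h$ at $x_j$. From then on $h(x_j)\le t_j$.
* If (iii) fails for $j$, add $j$ to $I$ and lower $h$ at $x_j$. Each earlier $i\in I$ has $d(x_i,x_j)\ge\eta a$, so the new values $h(x_i)$ and $h(x_j)$ are at most $d(x_i,x_j)$. Thus (ii) is preserved.

Each move occurs at most once for each $j$. The process stops after at most $2n$ moves, and then (i)–(iv) hold.

**Step 4: splitting off bubbles.** Let $Y=\{(x,t):0\le t\le h(x)/2\}$. For $i\in I$ put $r_i=h(x_i)/4$ and
$$D_i=\{(x,t):t\ge0,\ d(x,x_i)^2+t^2\le r_i^2\}.$$
These half-balls are disjoint by (ii). They lie in $Y$ because $h$ is $\frac12$-Lipschitz.

If $t_j\ge h(x_j)$, then on $Q_j$ we have $t\ge\frac34t_j>\frac9{16}t_j\ge h(x)/2$. So $Q_j$ misses $Y$.

Otherwise $t_j<\eta h(x_j)$. For the index $i$ in (iii) we have $h(x_j)\le2h(x_i)$. Hence on $Q_j$,
$$d(x,x_i)+t\le\eta h(x_j)+\tfrac54t_j\le r_i/5 .$$
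Thus $Z\cap Y$ lies in the half-balls $D_i$, away from their hemispherical boundaries. Let $n_i$ be the number of the sets $Q_j$ that meet $D_i$. Then $\sum_in_i\le n$.

Define
$$f'(x)=U\Big(x,\sqrt{r_i^2-d(x,x_i)^2}\Big)\quad\text{on }B(x_i,r_i),$$
and $f'=f$ elsewhere. Moving vertically in $Y$ gives a homotopy from $f'$ to $g(x)=U(x,h(x)/2)$. Since $|Dg|\le C/h$, property (i) gives $\mathcal E([f'])\le C(n+1)$.

Let $b_i$ be the restriction of $U$ to the sphere $\partial D_i$, which is the union of the base and the hemisphere. By Lemma 2.2(b),
$$\mathcal E([f])\le\mathcal E([f'])+\sum_{i\in I}\mathcal E([b_i]).$$

In normal coordinates at $x_i$, the set $D_i$ is the closure of a hyperbolic half-space in the half-space model. The nearest-point retraction $\pi$ onto it is $1$-Lipschitz and extends continuously to $\overline{\mathbb H}$. It maps the exterior of $D_i$ to the hemisphere, and it maps $S^m$ homeomorphically onto $\partial D_i$.

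Consequently $U\circ\pi$ is defined outside $Z\cap D_i$, has bounded hyperbolic derivative, and has boundary class $\pm[b_i]$. The set $Z\cap D_i$ is covered by $Cn_i$ unit balls. Proposition 3.3 gives $\mathcal E([b_i])\le Cn_i$. This proves (4.3) and Theorem A. ∎

## 5. Proof of Theorem B

Put $\varepsilon=p-m$. By (2.3), $\varepsilon\mathcal E_p(\alpha)\le(1+C\varepsilon)\mathcal E(\alpha)$. It therefore suffices to prove, for small $\varepsilon$, that
$$\mathcal E([f])\le(1+C\varepsilon^{1/m})\,\varepsilon J\tag{5.1}$$
for every continuous $f:S^m\to N$ with $J:=\mathcal E_p(f)<\infty$.

View $f$ as a map on $\mathbb R^m$ with a limit at infinity. Let $\phi\in C_c^\infty(B_1)$ be a radial probability density, and put
$$F(x,t)=\int\phi(y)f(x+ty)\,dy .$$
This map is smooth and $C$-Lipschitz on $\mathbb H$. It is continuous on $\overline{\mathbb H}$, with boundary values $f$.

**Step 1: second differences are small.** Since $p\ge2$, Clarkson's inequality
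$$|a+b|^p+|a-b|^p\le2^{p-1}(|a|^p+|b|^p)$$
holds in $\mathbb R^\nu$. Apply it to $a=f(x+h)-f(x)$ and $b=f(x)-f(x-h)$, and integrate against $|h|^{-2m}dx\,dh$. The term $|a+b|^p$ contributes exactly $2^mJ$. Hence
$$S^p:=\iint\frac{|f(x+h)+f(x-h)-2f(x)|^p}{|h|^{2m}}\,dx\,dh\le(2^p-2^m)J\le C\varepsilon J .$$
This is an elementary form of the gain of $(1-s)^{1/p}$ in [BSY, Theorem 1.2]. Since $\varepsilon^{1/p}\le C\varepsilon^{1/m}$, we get $S\le C\varepsilon^{1/m}J^{1/p}$.

If $\psi$ is bounded, even, supported in $B_1$ and has mean zero, then
$$\Big|\int\psi(y)f(x+ty)\,dy\Big|^p\le Ct^{-m}\int_{|h|<t}|f(x+h)+f(x-h)-2f(x)|^p\,dh .$$
Both $t\partial_tF$ and the entries of $t^2D_x^2F$ have this form. Integrating against $t^{-m-1}dx\,dt$ gives
$$\|t\partial_tF\|_{L^p(\mathbb H)}+\|t^2D_x^2F\|_{L^p(\mathbb H)}\le CS.\tag{5.2}$$

**Step 2: an almost sharp extension inequality.** For $\omega\in S^{m-1}$, Taylor's formula gives
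$$tD_xF(x,t)\omega=F(x+t\omega,t)-F(x,t)-\int_0^1(1-\sigma)\,t^2D_x^2F(x+\sigma t\omega,t)[\omega,\omega]\,d\sigma .$$
Averaging is a contraction on $L^p(dx)$, and
$$\int_{S^{m-1}}\int_0^\infty\|f(\cdot+t\omega)-f\|_p^p\,\frac{dt}{t^{m+1}}\,d\omega=J .$$
Together with (5.2), this yields
$$\Big(\int_{\mathbb H}\int_{S^{m-1}}|tD_xF\,\omega|^p\,d\omega\,d\mathrm{vol}\Big)^{1/p}\le J^{1/p}+CS .$$

Put $\Gamma=\|tD_xF\|+|S^{m-1}|^{1/m}|t\partial_tF|$. Hölder's inequality in $\omega$ costs only a factor $|S^{m-1}|^{1/m-1/p}=1+O(\varepsilon)$. Using (5.2) again,
$$\|\Gamma\|_{L^p(\mathbb H)}\le(1+C\varepsilon^{1/m})J^{1/p}.\tag{5.3}$$

For any $m$-plane $V\subset T_z\mathbb H$, projection onto the horizontal plane is a contraction. By (2.1) and the triangle inequality, in the hyperbolic metric,
$$\|DF(z)|_V\|\le\Gamma(z).\tag{5.4}$$

**Step 3: the bad set.** By Jensen's inequality,
$$|F(x,t)-f(x)|^p\le Ct^m\int\frac{|f(x)-f(y)|^p}{|x-y|^{2m}}\,dy .$$
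Integrating first in $t$, as in Section 4, gives
$$\operatorname{vol}\{\operatorname{dist}(F,N)>\varepsilon\}\le C\varepsilon^{-p}J .$$
By (3.3), the compact set $Z=\{\operatorname{dist}(F,N)\ge2\varepsilon\}$ is covered by $n\le C\varepsilon^{-2m-2}J$ unit balls.

Assume $2\varepsilon\le\tau$, and put $U=\Pi\circ F$ outside $Z$. If $Z$ is empty, (5.1) is trivial. Otherwise apply Lemmas 3.1 and 3.2 with $R=\varepsilon^{-2}$. By (5.4) and the bound on $D\Pi$,
$$(\tanh r)^m\,\mathcal E([f])\le(1+C\varepsilon)\int_{\Sigma_r}\Gamma^m\qquad(0<r\le R).\tag{5.5}$$

**Step 4: integration in $r$.** Multiply (5.5) by $e^{-ar}$, where $a=m\varepsilon/p$, and integrate over $(0,R)$. The function $1-\tanh^m r$ is integrable on $(0,\infty)$, so
$$\int_0^R(\tanh r)^me^{-ar}dr\ge\frac{1-e^{-aR}}a-C\ge\frac{1-C\varepsilon}\varepsilon .$$

By the coarea formula and Hölder's inequality,
$$\int_0^Re^{-ar}\int_{\Sigma_r}\Gamma^m\,dr\le\|\Gamma\|_{L^p(\mathbb H)}^m\Big(\int_{\{\rho\le R\}}e^{-m\rho}\,d\mathrm{vol}\Big)^{\varepsilon/p}.$$
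By (3.1), each shell of unit width in $\rho$ contributes at most $CRn$ to the last integral. That integral is therefore at most $CR^2n\le C\varepsilon^{-2m-6}J$. Using (5.3), we obtain
$$\frac{1-C\varepsilon}\varepsilon\,\mathcal E([f])\le(1+C\varepsilon^{1/m})\,(C\varepsilon^{-2m-6})^{\varepsilon/p}\,J^{m/p+\varepsilon/p}.$$
The exponent of $J$ is $1$, and the middle factor is $1+O(\varepsilon\log(1/\varepsilon))$. This proves (5.1). ∎

**Proof of the Corollary.** Minimizing (1.1) over a homotopy class gives $|\deg_H\alpha|\le C\mathcal E(\alpha)^{1+1/m}$. Likewise, (1.2) for one admissible $s<1$, combined with (2.2), gives $|\chi(\alpha)|\le C\mathcal E(\alpha)^{1+\ell/m}$. Theorem A gives $\mathcal E([f])\le C\Lambda(f)$. This proves parts 1 and 2.

For part 3, the mean of $|A\omega|^{-m}$ over $S^{m-1}$ equals $|\det A|^{-1}$ for invertible $A$. By Jensen's inequality, $\|A\|^m\ge|S^{m-1}|\,|\det A|$. Hence
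$$\mathcal E(\alpha)\ge|S^{m-1}|\,|S^m|\,|\deg\alpha|,$$
with equality for the class of the identity. Now $C_p=\sup_{\alpha\ne0}|\deg\alpha|/\mathcal E_p(\alpha)$, and Theorem B is uniform in $\alpha$. The limit follows. ∎

## 6. The seminorms $W^s_{p,q}$ and $E^s_{p,q}$

**Lemma 6.1.** Let $1<p,q<\infty$ and $0<s<1$, and let $f$ be a constant plus a Schwartz function. Then
$$[f]_{E^s_{p,q}}\le C[f]_{W^s_{p,q}},$$
where $C$ is independent of $s$ and locally bounded in $p$.

*Proof.* The kernel $\nabla P_t$ has mean zero and satisfies $|\nabla P_t(h)|\le Ct|h|(t+|h|)^{-m-3}$. Hence
$$t^{1-s}|\nabla_xu(x,t)|\le C\int\min\Big\{\frac{|h|}t,\frac t{|h|}\Big\}\frac{|f(x+h)-f(x)|}{|h|^s}\,\frac{dh}{|h|^m}.$$
By Schur's test, the $L^q(dt/t)$ norm of the left side is at most $Cw_f(x)$. Finally, $\partial_tu=\pm\sum_jR_j\partial_ju$, and the Riesz transforms $R_j$ are bounded on $L^p(\mathbb R^m;L^q(dt/t))$ [BCP]. ∎

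The reverse inequality holds uniformly for $\theta<s<1$ when $p>mq/(m+\theta q)$ [D, Theorem 1.14]. So the two seminorms are uniformly equivalent in that range, with no condition on the dual exponents.

**Proof of Theorem C.** The infimum $\mathcal E(\alpha)$ is unchanged if we restrict to smooth maps that are constant near $\infty$. By Lemma 6.1, it suffices to prove for such maps that
$$\mathcal E([f])\le C(1-s)^{p/q}[f]^p_{E^s_{p,q}},\qquad(1-s)^{p/q}[f]^p_{W^s_{p,q}}\le C\mathcal E(f).\tag{6.1}$$
Let $\mathcal M$ be the Hardy–Littlewood maximal operator.

For $0<r<t/2$ we have $\partial_tu(\cdot,t)=P_{t-r}*\partial_ru(\cdot,r)$ and $P_{t-r}\le2^mP_t$. Put $\beta=q(1-s)$, and average over $r\in(0,t/2)$ with the probability density $\beta(t/2)^{-\beta}r^{\beta-1}$. Hölder's inequality gives
$$|\partial_tu(x,t)|\le t^{s-1}G(x),\qquad G=C(1-s)^{1/q}\mathcal Me_f .$$
Thus $|u(x,t)-f(x)|\le t^sG(x)/s$. Since $p=m/s$, integrating first in $t$ gives
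$$\operatorname{vol}\{\operatorname{dist}(u,N)>\tau/2\}\le C\int G^p\le C(1-s)^{p/q}[f]^p_{E^s_{p,q}} .$$
The map $u$ is $C$-Lipschitz on $\mathbb H$ and continuous on $\overline{\mathbb H}$. Now (3.3) and Proposition 3.3, applied to $\Pi\circ u$, prove the first inequality in (6.1).

For the second, choose $b\in(1,m)$ with $mb/(m-b)\ge q$, and put $G_1=(\mathcal M|Df|^b)^{1/b}$. The Sobolev–Poincaré inequality, telescoping of averages, and the boundedness of $N$ give
$$\Big(t^{-m}\int_{B(x,t)}|f(y)-f(x)|^q\,dy\Big)^{1/q}\le C\min\{1,tG_1(x)\}.$$
Therefore
$$w_f(x)^q\le C\int_0^\infty\min\{1,tG_1(x)\}^q\,\frac{dt}{t^{1+sq}}\le\frac C{1-s}\,G_1(x)^{sq}.$$
Raise this to the power $p/q$ and integrate in $x$. Since $sp=m$ and $b<m$, the maximal theorem gives $\int G_1^m\le C\mathcal E(f)$. This proves (6.1). ∎

## References

[BCP] A. Benedek, A. P. Calderón, R. Panzone, *Convolution operators on Banach space valued functions*, Proc. Nat. Acad. Sci. USA 48 (1962).

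[BE] I. Benjamini, R. Eldan, *Convex hulls in the hyperbolic space*, arXiv:1105.6017.

[BBM1] J. Bourgain, H. Brezis, P. Mironescu, *Another look at Sobolev spaces*, in Optimal Control and Partial Differential Equations, IOS Press, 2001, 439–455.

[BBM2] J. Bourgain, H. Brezis, P. Mironescu, *Lifting, degree, and distributional Jacobian revisited*, Comm. Pure Appl. Math. 58 (2005), 529–551.

[BBN] J. Bourgain, H. Brezis, H.-M. Nguyen, *A new estimate for the topological degree*, C. R. Math. Acad. Sci. Paris 340 (2005), 787–791.

[BSY] D. Brazke, A. Schikorra, P.-L. Yung, *Bourgain–Brezis–Mironescu convergence via Triebel–Lizorkin spaces*, arXiv:2109.04159.

[D] A. Dughayshim, *Asymptotic behaviour of fractional seminorms*, arXiv preprint, 2024; version of June 2025.

[E] C. L. Epstein, *The hyperbolic Gauss map and quasiconformal reflections*, J. Reine Angew. Math. 372 (1986).

[HR] R. Hardt, T. Rivière, *Connecting rational homotopy type singularities*, Acta Math. 200 (2008).

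[J] R. L. Jerrard, *Lower bounds for generalized Ginzburg–Landau functionals*, SIAM J. Math. Anal. 30 (1999).

[MS] K. Mazowiecka, A. Schikorra, *$s$-stability for $W^{s,n/s}$-harmonic maps in homotopy groups*, arXiv:2308.14620.

[N1] H.-M. Nguyen, *Some new characterizations of Sobolev spaces*, J. Funct. Anal. 237 (2006).

[N3] H.-M. Nguyen, *A refined estimate for the topological degree*, arXiv:1710.02994.

[PS] W. Park, A. Schikorra, *Quantitative estimates for fractional Sobolev mappings in rational homotopy groups*, arXiv:2207.04207.

[R] T. Rivière, *Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$*, Comm. Anal. Geom. 6 (1998).

[S] E. Sandier, *Lower bounds for the energy of unit vector fields and applications*, J. Funct. Anal. 152 (1998).

[SVS] A. Schikorra, J. Van Schaftingen, *An estimate of the Hopf degree of fractional Sobolev mappings*, Proc. Amer. Math. Soc. 148 (2020), 2877–2891.

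[VS] J. Van Schaftingen, *Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps*, Adv. Nonlinear Anal. 9 (2020); arXiv:1811.01706.
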